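\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[colorlinks=false,hyperindex]{hyperref}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\codim}{\operatorname{codim}}
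\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\hd}{\widehat{d}}
\newcommand{\defi}[1]{\textsf{#1}}

\title{First Order Systems Have At Most Exponential Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
We prove that a consistent system of $m$ first order algebraic differential equations has differential codimension at most $m2^m$, whatever the degrees and the number of unknowns. We also prove that exponential growth occurs, so this bound takes the place of the Dimension Conjecture for such systems.
\end{abstract}
\tableofcontents

\section{Introduction}

This paper determines, up to a constant in the exponent, how many arbitrary functions a given number of first order algebraic differential equations can remove.

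For algebraic equations the answer is Krull's principal ideal theorem: each equation lowers the dimension by at most one. For differential equations the relevant invariant of a system $\Sigma$ is its \defi{differential dimension} $\dim^{\partial}(\Sigma)$, which counts the arbitrary functions in a general solution. When there are none, the \defi{dimension} $\dim(\Sigma)$ counts the constants of integration. Two classical conjectures predict that the naive counts of these parameters are valid bounds.

Let $(K,\partial)$ be a differential field of characteristic zero, let $u_1,\ldots,u_m\in K\lbrace x_1,\ldots,x_n\rbrace$, and put
$$\Sigma=\Spec K\lbrace x_1,\ldots,x_n\rbrace/[u_1,\ldots,u_m].$$

\begin{conjecture}[Dimension Conjecture {\cite[pg 178]{Ritt1950}, \cite{Cohn1983}}]\label{C:dc}
Each irreducible component of $\Sigma$ has differential dimension at least $n-m$.
\end{conjecture}

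\begin{conjecture}[Jacobi Bound Conjecture {\cite{Ritt1935,Kolchin1968}}]\label{C:jbc}
When $m=n$, each finite dimensional irreducible component of $\Sigma$ has dimension at most
$J(u_1,\ldots,u_n)=\max_{\rho\in S_n}\sum_{i}\ord^{\partial}_{x_i}(u_{\rho(i)})$.
\end{conjecture}

The second conjecture has a \defi{weak} and a \defi{strong} form, in which an absent variable has order $0$ and $-\infty$ respectively. Cohn \cite{Cohn1983} deduced the first conjecture from the second. The converse is the subject of a paper of Dupuy and Zureick-Brown \cite{DZBa}, and Li \cite{Li2026} has proved the equivalence for any number of derivations.

The Dimension Conjecture is known for one equation and for linear systems \cite{Ritt1950}, and for generic systems \cite{GLY}. The Jacobi bound is known under regularity hypotheses on the component \cite{KMP,DZBb}, and Lando \cite{Lando1970} proved its weak form in order one. We refer to \cite{Li2026}, where both conjectures are listed as open, for further cases. Naming derivatives as new unknowns does not change $n-m$, so the Dimension Conjecture reduces to systems of order at most one. Even for these we know of no earlier general lower bound on $\dim^{\partial}(\Sigma)$ in terms of $n$ and $m$ alone.

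Our main theorem is such a bound. It makes no assumption of genericity, regularity or reducedness.

\begin{theorem}\label{T:main}
Suppose that $u_1,\ldots,u_m$ have order at most one, and that at most $r$ of them involve derivatives. If $\Sigma$ is nonempty, then
$$\dim^{\partial}(\Sigma)\geq n-2^{r}m.$$
More precisely, for every solution $\eta$ there is a solution $\zeta$ with $\trdeg^{\partial}_K K\langle\zeta\rangle\geq n-2^rm$ such that every differential polynomial over $K$ of order at most one which vanishes at $\zeta$ vanishes at $\eta$.
\end{theorem}

For $r=0$ this is Krull's bound. In general the bound is linear in the number of algebraic equations and exponential in the number of differential equations. The next theorem shows that this shape is correct. We give $\QQ(t)$ the derivation $d/dt$, and solutions are allowed in any differential field containing it.

\begin{theorem}\label{T:sharp}
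For all $c\geq 1$ and $k\geq 0$ there is a system over $\QQ(t)$ in $2^kc$ unknowns, made of $c$ algebraic equations and $2k$ equations of order at most one, whose only solution is $0$.
\end{theorem}

Thus the factor $2^r$ in Theorem~\ref{T:main} cannot be replaced by anything smaller than $2^{\lfloor r/2\rfloor}$, and in particular Conjecture~\ref{C:dc} fails. The two theorems together say how many first order equations are needed to determine $n$ functions.

\begin{corollary}\label{C:log}
Let $n\geq 2$, and suppose that $K$ contains an element with derivative $1$. Let $m(n)$ be the least number of equations in a consistent system over $K$ of order at most one, in $n$ unknowns, with differential dimension zero. Then
$$\log_2 n-\log_2\log_2 n\;\leq\; m(n)\;\leq\; 2\lceil \log_2 n\rceil .$$
\end{corollary}

Each further order of differentiation adds another exponential. Put $n_1=6$ and $n_{h+1}=2^{n_h/2}$. The sequence $6,8,16,256,2^{128},\ldots$ grows as a tower of exponentials of height $h-O(1)$.

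\begin{theorem}\label{T:tower}
Let $h\geq 1$. Over $\QQ(t)$ there exist
\begin{enumerate}
\item five equations of order at most $h$ in $n_h$ unknowns whose only solution is $0$;
\item an irreducible system of $n_h$ equations in $n_h$ unknowns which has dimension $n_h-1$, and whose weak and strong Jacobi numbers are equal and at most $5(h+1)$.
\end{enumerate}
\end{theorem}

Li \cite[Theorem C]{Li2026} asks how weak a bound on the dimension would still imply Jacobi's, and shows that a failure of the Dimension Conjecture forces at least exponential growth in the sum of the orders of the equations. By Theorem~\ref{T:tower}, no tower of exponentials of fixed height, in that sum or in the Jacobi number, bounds the dimension.

We leave three questions open. The best base in place of $2$ in Theorem~\ref{T:main} is only located between $\sqrt2$ and $2$. We obtain the bound for the whole system and for the components described in Corollary~\ref{C:components}, but not for every component. Finally, we prove no analogue of Theorem~\ref{T:main} in order $h\geq2$, where Theorem~\ref{T:tower} shows that any bound must be at least a tower.

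\subsection{Strategy of proof}

A first order system is a closed subset $X$ of the space $\AA^{2n}$ of pairs $(x,v)$, where $v$ stands for $x'$. Say that $X$ is irreducible and projects densely to $Y\subset\AA^n$. If $v$ is tangent to $Y$ at the generic point of $X$, then $X$ has a generic solution and we can read off its differential dimension. If not, we impose tangency. This may shrink $Y$, and then we must start again.
\medskip

\noindent\underline{\emph{Main issues}}: The new $Y$ may lie in the singular locus of the old one. The tangency equations already imposed then say nothing, so we need to control
\begin{enumerate}
\item the number of rounds, independently of $n$, and
\item the codimension lost in each round.
\end{enumerate}
\medskip

\noindent\underline{\emph{Counting on Nash blow-ups}}: We keep a record of the limiting conormal spaces of all the earlier $Y$'s. These spaces are nested (Lemma~\ref{L:specialization}), so on the resulting blow-up each tangency condition is paid for only once. A dimension count there shows that at most $r+1$ rounds occur.
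\medskip

\noindent\underline{\emph{Limiting contraction}}: A large subvariety of the blow-up can have a small image in $X$. However, the tangency conditions form a section of a globally generated bundle, and the image of such a zero locus has codimension at most the rank (Lemma~\ref{L:no-contraction}). So the codimension in $\AA^{2n}$ at most doubles in each round.
\medskip

\noindent\underline{\emph{The halving trick}}: Doubling really happens. Brotbek and Darondeau's varieties with ample cotangent bundle give a cone in $\AA^{2c}$, cut out by $c$ equations, whose space of first jets away from the vertex is affine. We show that two first order equations then single out the vertex. So $2c$ equations can be traded for $c$ equations of the same order and two of the next order. Iterating this trade proves Theorems~\ref{T:sharp} and~\ref{T:tower}.

Two older ideas lie behind the last step. Ritt \cite[Chapter VII, \S1]{Ritt1950} found a general component, defined using the cone over five points of $\PP^1$, which meets a hyperplane only at the origin. The affineness of jet spaces of non-isotrivial varieties goes back to Grauert \cite{Grauert} and Buium \cite{Buium1993}.

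\section{Background}

\subsection{Notation and Conventions}

All differential fields are ordinary and of characteristic zero. A \defi{solution} of $\Sigma$ is a common zero $\zeta$ of the $u_i$ in a differential field extension of $K$, and $\Sigma$ is \defi{consistent} if it has one. The differential dimension of $\Sigma$ is the maximum of $\trdeg^{\partial}_KK\langle\zeta\rangle$ over all solutions, which is also the maximum over the generic points of the components. The dimension is defined in the same way using ordinary transcendence degree. See \cite{Kolchin1973} for these notions.

A \defi{variety} is an integral separated scheme of finite type over a field. A \defi{subbundle} is a subsheaf which is locally a direct summand. Orthogonality, written $\perp$, refers to the standard bilinear form.

For $f\in K[x_1,\ldots,x_n]$, let $f^{\partial}$ be the result of applying $\partial$ to the coefficients, and put
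$$\hd f=\left(f^{\partial},\frac{\partial f}{\partial x_1},\ldots,\frac{\partial f}{\partial x_n}\right).$$
The chain rule reads $f(x)'=\hd f\cdot(1,x')$.

\subsection{Conormal Spaces and Differential Kernels}

From here to the end of the proof of Proposition~\ref{P:kernel}, the differential field $K$ is algebraically closed and all varieties are over $K$.

\begin{definition}
Let $Y\subset\AA^n$ be a closed subvariety. Its \defi{conormal space} $N_Y\subset K(Y)^{n+1}$ is the $K(Y)$-span of the vectors $\hd f$, for $f$ in the ideal of $Y$. A derivation $D$ on a $K$-algebra has \defi{slope} $\lambda$ if $D(a)=\lambda\,\partial a$ for all $a\in K$.
\end{definition}

\begin{lemma}\label{L:conormal}
Let $E\supset K(Y)$ be a field. A vector $(\lambda,w)\in E\times E^n$ is orthogonal to $N_Y$ if and only if there is a derivation $D\colon K(Y)\to E$ of slope $\lambda$ with $Dx=w$. Moreover $\dim N_Y=\codim Y$, and some vector $(1,w)$ is orthogonal to $N_Y$.
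\end{lemma}
\begin{proof}
The unique derivation $K[x]\to E$ of slope $\lambda$ with $Dx=w$ is $f\mapsto \hd f\cdot(\lambda,w)$. It descends to $K(Y)$ exactly when it kills the ideal of $Y$. The slope and the values on a transcendence basis of $K(Y)/K$ can be chosen freely, and they determine the derivation. Hence $N_Y^{\perp}$ has dimension $1+\dim Y$ and contains a vector with $\lambda=1$.
\end{proof}

\begin{definition}
Let $X\subset\AA^{2n}$ be a closed subvariety, with coordinates $(x,v)$, and let $Y$ be the closure of its projection to the $x$-space. We call $X$ a \defi{kernel} if $(1,v)\perp N_Y$ at the generic point of $X$.
\end{definition}

The following is the standard realization of a differential kernel, as in \cite{Lando1970}.

\begin{lemma}\label{L:realization}
If $X$ is a kernel, there is a tuple $\zeta$ in a differential field extension of $K$ such that $(\zeta,\zeta')$ is a generic point of $X$ and $\trdeg^{\partial}_KK\langle\zeta\rangle=\dim X-\dim Y$.
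\end{lemma}
\begin{proof}
Write $K(X)=K(x,v)$. Lemma~\ref{L:conormal} gives a derivation $D\colon K(x)\to K(x,v)$ extending $\partial$ with $Dx=v$. After renumbering, $v_1,\ldots,v_e$ is a transcendence basis of $K(x,v)/K(x)$, where $e=\dim X-\dim Y$. Put $v_i^{(0)}=v_i$, and let $L$ be obtained from $K(x,v)$ by adjoining indeterminates $v_i^{(j)}$ for $i\leq e$ and $j\geq1$. Extend $D$ by $Dv_i^{(j)}=v_i^{(j+1)}$. The field $L$ is algebraic over the field on which $D$ is now defined, so $D$ extends to a derivation of $L$. Then $L=K\langle x\rangle$ has differential transcendence basis $x_1,\ldots,x_e$, and we take $\zeta=x$.
\end{proof}

\section{Limits of Conormal Spaces}

\begin{definition}
Let $B\to\AA^n$ be a morphism from a variety, and let $Y$ be the closure of its image. A subbundle $\Ncal\subset\Ocal_B^{n+1}$ is \defi{conormal} if its generic fiber is contained in $N_Y\otimes K(B)$.
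\end{definition}

Our first lemma is a form of the fact that Whitney's condition (a) holds generically \cite{Whitney}. We include a proof because the derivation of $K$ is involved.

\begin{lemma}\label{L:specialization}
If $\Ncal$ is conormal for $B\to\AA^n$ and $B_0\subset B$ is a closed subvariety, then $\Ncal|_{B_0}$ is conormal for $B_0\to\AA^n$.
\end{lemma}
\begin{proof}
Let $Y_0$ be the closure of the image of $B_0$. Take a resolution of singularities $\widetilde B\to B$ and a point $b\in\widetilde B$ above the generic point of $B_0$. Let $A$ be the local ring of $b$ and let $\kappa\supset K(B_0)\supset K(Y_0)$ be its residue field. It is enough to show that every $(\lambda,w)\in K(Y_0)^{n+1}$ which is orthogonal to $N_{Y_0}$ is orthogonal to $\Ncal\otimes\kappa$.

By Lemma~\ref{L:conormal} there is a derivation $\overline D$ of $K(Y_0)$ of slope $\lambda$ with $\overline Dx=w$. Extend it to $\kappa$. Choose \'etale coordinates $z_1,\ldots,z_d$ on $\widetilde B$ near $b$, and choose a lift $\widetilde\lambda\in A$ of $\lambda$. Since $A$ is formally \'etale over $K[z]$, there is a derivation $D$ of $A$ of slope $\widetilde\lambda$ such that each $Dz_i$ lifts $\overline D\,\overline z_i$. The derivations $a\mapsto\overline{Da}$ and $a\mapsto \overline D\,\overline a$ from $A$ to $\kappa$ agree on $K[z]$, so they are equal. Thus $(\widetilde\lambda,Dx)\in A^{n+1}$ lifts $(\lambda,w)$.

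Now $D$ extends to $K(B)$ and restricts to a derivation $K(Y)\to K(B)$. By Lemma~\ref{L:conormal}, $(\widetilde\lambda,Dx)$ is orthogonal to $N_Y$, and hence to $\Ncal\otimes A$. Reducing modulo the maximal ideal gives the result.
\end{proof}

Our second lemma is a geometric relative of the generalized principal ideal theorem of Eisenbud and Evans \cite{EE}. The point is that it bounds the codimension of the \emph{image} of a zero locus.

\begin{lemma}\label{L:no-contraction}
Let $p\colon Z\to X$ be a proper surjective morphism of varieties, let $\Ncal\subset\Ocal_Z^{e}$ be a subbundle of rank $c$, and let $\xi\in\Ocal(X)^e$. Let $Z_0\subset Z$ be the closed set where $p^*\xi\perp\Ncal$. Then every irreducible component of $p(Z_0)$ has codimension at most $c$ in $X$.
\end{lemma}
\begin{proof}
The total space of $\Ncal^{\perp}$ is an irreducible closed subset of $Z\times\AA^e$. Its image $T\subset X\times\AA^e$ is irreducible and closed. Every fiber of $T\to X$ contains a linear space of dimension $e-c$, so $\dim T\geq\dim X+e-c$. The intersection of $T$ with the graph of $\xi$ is a copy of $p(Z_0)$, and it is cut out in $T$ by $e$ equations. By Krull's theorem its components have dimension at least $\dim X-c$.
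\end{proof}

\section{Proof of The Dimension Bound}

\begin{proposition}\label{P:kernel}
Let $X\subset\AA^{2n}$ be a closed subvariety through the origin, and let $Y\subset\AA^n$ be the closure of its projection. Put $m=\codim X$ and $r=m-\codim Y$. Then there is a kernel $X^*\subset X$ through the origin such that the closure $Y^*$ of its projection satisfies
$$\dim X^*-\dim Y^*\geq n-2^rm.$$
\end{proposition}
\begin{proof}
We construct a sequence of stages. Stage $k\geq1$ consists of
\begin{itemize}
\item a variety $B_k$ with a proper morphism to $\AA^n$, whose image we call $Y_k$;
\item a conormal subbundle $\Ncal_k\subset\Ocal_{B_k}^{n+1}$, whose rank we call $\nu_k$;
\item a closed subvariety $Z_k\subset B_k\times\AA^n$ dominating $B_k$, whose image in $\AA^n\times\AA^n$ we call $X_k$.
\end{itemize}
The set $X_k$ is closed by properness, and $Y_k$ is the closure of its projection. We require that
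\begin{enumerate}
\item[(a)] $0\in X_k\subset X$;
\item[(b)] $(1,v)\perp\Ncal_k$ on $Z_k$;
\item[(c)] $\dim Z_k\geq 2n-m-\nu_k$;
\item[(d)] $\codim X_k\leq 2^{k-1}m$.
\end{enumerate}
For the first stage take $B_1=Y$, $\Ncal_1=0$ and $Z_1=X$.
\medskip

\noindent\emph{The base cannot be small.} Over $K(B_k)$, the condition $(1,v)\perp\Ncal_k$ has a solution by Lemma~\ref{L:conormal}, so it defines an affine space of dimension $n-\nu_k$. By (b) this space contains the generic fiber of $Z_k\to B_k$. Together with (c) this gives
\begin{equation}\label{E:base}
\dim B_k\geq n-m.
\end{equation}

\noindent\emph{Construction of the next stage.} Put $c=\codim Y_k$, and note that $c\leq\codim X_k$. The space $N_{Y_k}$ defines a rational map from $B_k$ to the Grassmannian of $c$-dimensional subspaces of $K^{n+1}$. Let $B'$ be the closure of its graph, so that $B'\to B_k$ is proper and birational. The tautological subbundle $\Ncal'\subset\Ocal_{B'}^{n+1}$ has generic fiber $N_{Y_k}\otimes K(B')$. It contains the pullback of $\Ncal_k$ at the generic point and therefore everywhere. The quotient $\Ncal'/\Ncal_k$ is locally free of rank $c-\nu_k$.

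Let $Z'\subset B'\times\AA^n$ be the closure of the generic fiber of $Z_k\to B_k$. Then $Z'\to Z_k$ is proper and birational, so the map $p\colon Z'\to X_k$ is proper and surjective. Let $Z''\subset Z'$ be the closed set where $(1,v)\perp\Ncal'$.

We claim that $0\in p(Z'')$. Choose a closed point $(b,0)\in Z'$ above the origin of $\AA^{2n}$. By Lemma~\ref{L:specialization} with $B_0=\{b\}$, the fiber $\Ncal'_b$ lies in the conormal space of the point $0\in\AA^n$. That space is $\{0\}\times K^n$, which is orthogonal to $(1,0)$. So $(b,0)\in Z''$.

Let $X_{k+1}$ be an irreducible component of $p(Z'')$ through the origin, and let $Z_{k+1}$ be an irreducible component of $Z''$ mapping onto it. Let $B_{k+1}\subset B'$ be the closure of the image of $Z_{k+1}$, and put $\Ncal_{k+1}=\Ncal'|_{B_{k+1}}$. This bundle has rank $\nu_{k+1}=c$, and it is conormal by Lemma~\ref{L:specialization}.

Conditions (a) and (b) hold by construction. Since $(1,v)$ is already orthogonal to $\Ncal_k$ on $Z'$, the set $Z''$ is the zero locus of a section of $(\Ncal'/\Ncal_k)^{\vee}$. Hence
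$$\dim Z_{k+1}\geq\dim Z_k-(c-\nu_k)\geq 2n-m-\nu_{k+1},$$
which is (c). Lemma~\ref{L:no-contraction}, applied with $\xi=(1,v)$, gives
\begin{equation}\label{E:loss}
\dim X_{k+1}\geq\dim X_k-c.
\end{equation}
Therefore $\codim X_{k+1}\leq2\codim X_k$, which is (d).
\medskip

\noindent\emph{Termination.} Either $B_{k+1}=B'$ or $\dim B_{k+1}<\dim B_k$. We have $\dim B_1=n-m+r$, so by \eqref{E:base} the first alternative occurs for some $k\leq r+1$. For this $k$ we have $Y_{k+1}=Y_k$, and the generic fiber of $\Ncal_{k+1}$ is the whole conormal space of $Y_k$. By (b), $X_{k+1}$ is a kernel. Finally, \eqref{E:loss} and (d) give
$$\dim X_{k+1}-\dim Y_{k+1}\geq(\dim X_k-c)-(n-c)=n-\codim X_k\geq n-2^rm. \qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
We may assume $r\leq m$. Replace $K$ by an algebraic closure of $K\langle\eta\rangle$. This is harmless, since elements which are differentially independent over the larger field remain so over the smaller one. After the substitution $x\mapsto x+\eta$, which preserves orders, we may assume $\eta=0$.

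Number the equations so that $u_1,\ldots,u_{m-r}\in K[x]$. Let $Y_0\subset\AA^n$ be a component through the origin of their common zero set. Regard the other $r$ equations as polynomials in $(x,v)$, and let $X$ be a component through the origin of their zero set in $Y_0\times\AA^n$. The closure $Y$ of the projection of $X$ lies in $Y_0$, so Krull's theorem gives
$$\codim X\leq\codim Y_0+r\leq m,\qquad \codim X-\codim Y\leq r.$$
Apply Proposition~\ref{P:kernel} to $X$, and then Lemma~\ref{L:realization} to $X^*$. We obtain $\zeta$, of differential transcendence degree at least $n-2^rm$, with $(\zeta,\zeta')$ generic in $X^*$. It is a solution because $X^*\subset X$. A polynomial in $(x,v)$ which vanishes at $(\zeta,\zeta')$ vanishes on $X^*$, and hence at the origin.
\end{proof}

\begin{corollary}\label{C:components}
In the setting of Theorem~\ref{T:main}, let $\Sigma_1$ be a component of $\Sigma$. Suppose that for each other component there is a differential polynomial of order at most one which vanishes on it but not on $\Sigma_1$. Then $\dim^{\partial}(\Sigma_1)\geq n-2^rm$.
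\end{corollary}
\begin{proof}
Let $\eta$ be a generic point of $\Sigma_1$. The solution $\zeta$ of Theorem~\ref{T:main} lies on no other component, so it lies on $\Sigma_1$.
\end{proof}

\section{Two Equations For A Zero Section}\label{S:zero-section}

This section contains the commutative algebra needed for the examples. Let $S=\bigoplus_{j\in\ZZ}S_j$ be a graded domain such that $R=S_0$ is finitely generated over a field and $S_1S_{-1}=R$. Put $A=\Spec R$. The $S_j$ are invertible $R$-modules, and locally on $A$ we have $S=R[s,s^{-1}]$ with $\deg s=1$. We write $S_{\geq j}$, $S_{\leq j}$ and $S_{[i,j]}$ for the sums of the graded pieces in the indicated ranges.

\begin{proposition}\label{P:pair}
There are $F_1,F_2\in S_{\geq1}$ which generate the unit ideal of $S$.
\end{proposition}

Geometrically, $F_1$ and $F_2$ cut out the zero section of the line bundle $\Spec S_{\geq0}$ as a set. They cannot in general be homogeneous.

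Let $\pi\colon P\to A$ be the $\PP^1$-bundle glued from $P_+=\Spec S_{\geq0}$ and $P_-=\Spec S_{\leq0}$. Let $\Delta_0$ and $\Delta_\infty$ be its sections $s=0$ and $s=\infty$. Then $P_-=P\setminus\Delta_0$, and $H^0(P,\Ocal(j\Delta_0))=S_{[-j,0]}$ for $j\geq0$. We use the following result.

\begin{theorem}[Horrocks \cite{Horrocks}]\label{T:horrocks}
Over a Noetherian local ring, the restriction to $\AA^1$ of a vector bundle on $\PP^1$ is free.
\end{theorem}

The next lemma is Quillen's patching argument \cite{Quillen}, carried out with a uniform bound on degrees.

\begin{lemma}\label{L:bounded}
For every $\ell\geq1$ there is an integer $e$ with the following property. Let $\Ecal$ be a rank two vector bundle on $P$ such that $\Ecal|_{\Delta_\infty}$ is free and the restriction of $\Ecal$ to each fiber of $\pi$ is $\Ocal(j)\oplus\Ocal(-j)$ for some $0\leq j\leq\ell$. Then $\Ecal|_{P_-}$ has a basis consisting of global sections of $\Ecal(e\Delta_0)$.
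\end{lemma}
\begin{proof}
\emph{Step 1: a presentation of fixed size.} On every fiber, $\Ecal(\ell\Delta_0)$ is globally generated and has vanishing $H^1$. So $V_0=\pi_*\Ecal(\ell\Delta_0)$ is locally free of rank $2\ell+2$, its formation commutes with base change, and $\pi^*V_0\to\Ecal(\ell\Delta_0)$ is surjective. On every fiber the kernel has no cohomology, so it is $\Ocal(-1)^{2\ell}$. Hence there is an exact sequence
$$0\to(\pi^*V_1)(-\Delta_0)\xrightarrow{\ \alpha+\beta\ }\pi^*V_0\to\Ecal(\ell\Delta_0)\to0,$$
where $V_1$ is locally free of rank $2\ell$ on $A$, $\alpha\in\Hom(V_1,V_0)$ and $\beta\in\Hom(V_1,V_0)\otimes S_{-1}$. Over $P_-$ this presents $\Ecal$ as the cokernel of $\alpha+\beta$. Over $\Delta_\infty$ it shows that $\coker\alpha\cong R^2$.
\medskip

\noindent\emph{Step 2: local trivializations.} Let $\mathcal P$ be the scheme of pairs $(\alpha,\beta)$ of $(2\ell+2)\times2\ell$ matrices such that $\lambda\alpha+\mu\beta$ is injective for all $(\lambda:\mu)\in\PP^1$. It is open in an affine space. The cokernel of the universal pencil is a vector bundle on $\PP^1\times\mathcal P$. By Theorem~\ref{T:horrocks}, near each point of $\mathcal P$ the columns of $\alpha+T\beta$ are the first columns of an invertible matrix $C(T)$ with polynomial entries. The matrix $H(T)=C(T)C(0)^{-1}$ satisfies $H(T)\alpha=\alpha+T\beta$. Cover $\mathcal P$ by finitely many such neighborhoods, say $q$ of them, and let $\delta$ bound the degrees in $T$ of the matrices $H$ and $H^{-1}$. The numbers $q$ and $\delta$ do not depend on $\Ecal$.

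A vector bundle on $A$ is trivial near any finite set of points. Applying this to the generic points of the part of $A$ not yet covered, we cover $A$ by at most $\dim A+1$ open sets on which $V_0$, $V_1$ and $S_1$ are all trivial. Each of these sets maps to $\mathcal P$. Pull back the cover of $\mathcal P$ and substitute $T=\sigma s^{-1}$, where $\sigma$ is an indeterminate. We obtain a cover of $A$ by nonempty open sets $A_1,\ldots,A_w$, with $w\leq q(\dim A+1)$, and automorphisms $H_i(\sigma)$ of $V_0\otimes S_{\leq0}[\sigma]$ over $A_i$ such that
$$H_i(\sigma)\alpha=\alpha+\sigma\beta.$$
Both $H_i(\sigma)$ and its inverse are polynomials in $\sigma$ with coefficients in $\End(V_0)\otimes S_{[-\delta,0]}$.
\medskip

\noindent\emph{Step 3: patching.} With a second indeterminate $\tau$, write
$$H_i(\sigma+\tau)H_i(\sigma)^{-1}=1+\tau\Gamma_i(\sigma,\tau),\qquad H_i(\sigma)H_i(\sigma+\tau)^{-1}=1+\tau\Gamma_i^*(\sigma,\tau).$$
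The coefficients of the polynomials $\Gamma_i$ and $\Gamma_i^*$ are finitely many sections of $\End(V_0)\otimes S_{[-2\delta,0]}$ over $A_i$. Some power $J_i$ of the ideal of $A\setminus A_i$ multiplies all of them into sections over $A$. The $J_i$ have no common zero, so $1=\tau_1+\cdots+\tau_w$ with $\tau_i\in J_i$. Put $\sigma_0=0$ and $\sigma_i=\tau_1+\cdots+\tau_i$.

Then $G_i=1+\tau_i\Gamma_i(\sigma_{i-1},\tau_i)$ is an automorphism of $V_0\otimes S_{\leq0}$ over all of $A$, and
$$G_i(\alpha+\sigma_{i-1}\beta)=\alpha+\sigma_i\beta.$$
Indeed, this identity and the formula for $G_i^{-1}$ hold on the dense open set $A_i$, and both sides are defined on $A$. The product $G=G_w\cdots G_1$ lies in $\End(V_0)\otimes S_{[-2\delta w,0]}$ and satisfies $G\alpha=\alpha+\beta$. So it induces an isomorphism from $(\coker\alpha)\otimes S_{\leq0}$ to $\Ecal|_{P_-}$.

Lift a basis of $\coker\alpha$ to $\epsilon_1,\epsilon_2\in V_0$. Then $G\epsilon_1$ and $G\epsilon_2$ are global sections of $(\pi^*V_0)(2\delta w\Delta_0)$ whose images form a basis of $\Ecal|_{P_-}$. We may take $e=\ell+2\delta q(\dim A+1)$.
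\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:pair}]
Choose generators $a_0,\ldots,a_\ell$ of the $R$-module $S_1$, with $\ell\geq1$, and let $e$ be as in Lemma~\ref{L:bounded}. Fix $M>\max(e,\ell)$ and put
$$\phi=\sum_{j=0}^{\ell}a_j^{M+j}\in S_{\geq M}.$$
Define a bundle $\Ecal$ on $P$ by gluing two submodules of $S^2$. Over $P_-$ take $(S_{\leq0})^2$, and over $P_+$ take
$$\{(p,q)\in S^2: p\in S_{\geq-M},\ p\phi-q\in S_{\geq M}\}.$$
Locally on $A$, the second module is free with coordinates $(s^Mp,\ s^{-M}(p\phi-q))$. The transition matrix has determinant $-1$, so $\Ecal$ has degree zero on each fiber. Clearly $\Ecal|_{\Delta_\infty}$ is free.

The pair $(1,0)$ is a global section with no zeros on $P_-$. Its coordinates on $P_+$ are $(s^M,s^{-M}\phi)$. On a given fiber it vanishes at $s=0$ to order $j$, where $j\leq\ell$ is the least index for which $a_j/s$ is nonzero there. On that fiber $\Ecal$ is thus an extension of $\Ocal(-j)$ by $\Ocal(j)$, and this extension splits.

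Lemma~\ref{L:bounded} now gives a basis $(p_1,q_1),(p_2,q_2)$ of $(S_{\leq0})^2$ such that
$$F_i=p_i\phi-q_i\in S_{\geq M-e}\subset S_{\geq1}.$$
The element $p_2F_1-p_1F_2=p_1q_2-p_2q_1$ is the determinant of this basis, so it is a unit.
\end{proof}

\section{The Halving Trick}

In this section $K=\QQ(t)$. Our geometric input is the equal degree case of the following theorem. For projective space it was also proved by Xie \cite{Xie}.

\begin{theorem}[Brotbek--Darondeau {\cite[Theorem 0.1]{BD}}]\label{T:BD}
Let $V$ be a smooth projective variety of dimension $N\geq2$ over an algebraically closed field of characteristic zero, with a very ample line bundle $\Ocal_V(1)$. If $N/2\leq c\leq N$ and $d$ is sufficiently large, then the intersection of $c$ general members of $|\Ocal_V(d)|$ has ample cotangent bundle.
\end{theorem}

\begin{lemma}\label{L:affine}
Let $c\geq2$ and $n=2c$. There are nonconstant forms $g_1,\ldots,g_c\in K[y_1,\ldots,y_n]$ such that the locally closed subscheme
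$$U=\{(y,v)\in\AA^{2n}: y\neq0,\ g_i(y)=0,\ \hd g_i(y)\cdot(1,v)=0 \text{ for all } i\}$$
is an affine variety over $K$.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{T:BD} to $V=\PP^{n-1}\times\PP^1$, which has dimension $2c$, with the bundle $\Ocal(1,1)$. Rational points are Zariski dense in the parameter space. So there are $c$ hypersurfaces defined over $\QQ$ which meet transversally in a smooth scheme $\Wcal$ with ample cotangent bundle. Let $t$ be the affine coordinate on $\PP^1$, and let $g_i\in\QQ[t][y]$ be the equations of these hypersurfaces.

The generic fiber $W\subset\PP^{n-1}_K$ of $\Wcal\to\PP^1$ is a smooth complete intersection of dimension $c-1\geq1$. Hence it is connected, and the matrix $(\partial g_i/\partial y_j)$ has rank $c$ along the punctured cone over $W$. It follows that $U$ is a bundle of affine spaces over that punctured cone, so $U$ is integral.

Let $\tau W$ be the subscheme of the tangent bundle $T\Wcal|_W$ on which $dt=1$. The form $dt$ is a section of the ample bundle $\Omega_{\Wcal}|_W$ on the projective $K$-variety $W$. In the projective bundle of tangent lines, $\tau W$ is the nonvanishing locus of the corresponding section of the ample line bundle $\Ocal(1)$. Thus $\tau W$ is affine.

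For $(y,v)\in U$, the image in $V$ of the tangent vector $v+\partial/\partial t$ at $(y,t)$ is tangent to $\Wcal$. This defines a morphism $U\to\tau W$. For each $l$, the open sets $y_l\neq0$ in $U$ and in $\tau W$ are affine, and the first is the preimage of the second. So the morphism is affine, and therefore $U$ is affine.
\end{proof}

\begin{proposition}[Halving Trick]\label{P:halving}
For every $c\geq1$ there are $G_1,\ldots,G_c\in K[x_1,\ldots,x_{2c}]$ and differential polynomials $f_1,f_2\in K\lbrace x_1,\ldots,x_{2c}\rbrace$ of order at most one such that the only solution of
$$G_1=\cdots=G_c=f_1=f_2=0$$
is $x=0$.
\end{proposition}
\begin{proof}
For $c=1$ take $G_1=x_1$ and $f_1=f_2=x_2$. Let $c\geq2$, and let $n$, $g_i$ and $U$ be as in Lemma~\ref{L:affine}.

The equations of $U$ are homogeneous in $(y,v)$. So $S=\Ocal(U)$ is a finitely generated graded domain with $\deg y_j=\deg v_j=1$, and $S_0$ is finitely generated. The $y_j$ have no common zero on the affine variety $U$, so they generate the unit ideal. Taking degree zero parts gives $S_1S_{-1}=S_0$. By Proposition~\ref{P:pair} there are $F_1,F_2\in S_{\geq1}$ with no common zero on $U$. These functions need not be polynomials in $(y,v)$, and we correct this by a ramified substitution.

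The ring $S[1/y_l]$ is a graded quotient of $K[y,v,1/y_l]$. Hence there is an $e\geq1$ such that for all $i$ and $l$ we have
\begin{equation}\label{E:denominators}
y_l^eF_i=Q_{il}(y,v)\quad\text{in } S,
\end{equation}
where $Q_{il}$ is a polynomial all of whose monomials have degree at least $e+1$. Put $d=e+2$, and define $\psi\colon\AA^{2n}\to\AA^{2n}$ in coordinates $(x,w)$ by
$$y_j=x_j^d,\qquad v_j=d\,x_j^{d-1}w_j.$$
Let $U'=\psi^{-1}(U)$, let $C\subset\Ocal(U')$ be the image of $K[x,w]$, and let $\mm=(x_1,\ldots,x_n)C$. Write $F$ for the pullback of $F_1$ or $F_2$ to $U'$.

Every $y_j$ and $v_j$ pulls back into $\mm^{d-1}$, and $(d-1)(e+1)=de+1$. So \eqref{E:denominators} gives $x_l^{de}F\in\mm^{de+1}$ for all $l$. Every monomial of degree $a=nde$ in $x$ is divisible by some $x_l^{de}$, and therefore
$$F\mm^a\subset\mm^{a+1}.$$
Thus $\mm^a$ is a $C[F]$-module. It is faithful because the $x_l$ have no common zero on $U'$, and it is finitely generated over $C$. The determinant trick gives $F^b\in\mm\, C[F]$ for some $b\geq1$. Hence
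$$F^{ab}\in\mm^aC[F]=\mm^a.$$
So for $i=1,2$, a positive power of $\psi^*F_i$ is the restriction to $U'$ of a polynomial $f_i(x,w)$ in the ideal $(x_1,\ldots,x_n)$.

Put $G_i(x)=g_i(x_1^d,\ldots,x_n^d)$, and regard $f_i(x,x')$ as a differential polynomial. All of these vanish at $x=0$. Suppose that $x\neq0$ is a common zero of the $G_i$ in a differential field extension of $K$, and put $y_j=x_j^d$. Differentiating $g_i(y)=0$ shows that $\psi(x,x')=(y,y')$ is a point of $U$. One of $F_1,F_2$ is nonzero at this point, so one of $f_1,f_2$ is nonzero at $(x,x')$.
\end{proof}

\section{Exponential and Tower Growth}

Call a system \defi{rigid} if its only solution is $0$. Setting some of the unknowns of a rigid system equal to zero leaves a rigid system.

\begin{proof}[Proof of Theorem~\ref{T:sharp}]
We induct on $k$. For $k=0$ take $x_1=\cdots=x_c=0$. Let $\Phi(y)=0$ be a rigid system of the required kind in $2^kc$ unknowns, and apply Proposition~\ref{P:halving} with $2^kc$ in place of $c$. The system
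$$\Phi(G(x))=0,\qquad f_1=f_2=0$$
in $2^{k+1}c$ unknowns is rigid, because its first equations are equivalent to $G(x)=0$. Substituting the algebraic polynomials $G$ does not raise orders, and we have added two equations of order at most one.
\end{proof}

Taking $c=2$ shows that for each even $m\geq2$ there is a rigid system of $m$ equations of order at most one in $2^{m/2}$ unknowns. Taking $c=3$ and $k=1$ gives five equations in six unknowns.

\begin{proof}[Proof of Corollary~\ref{C:log}]
An element with derivative $1$ generates a copy of $\QQ(t)$ in $K$. The upper bound follows from the preceding paragraph with $m=2\lceil\log_2n\rceil$. For the lower bound, Theorem~\ref{T:main} gives $n\leq m(n)2^{m(n)}$. If $m(n)\leq\log_2n$, this gives $2^{m(n)}\geq n/\log_2n$. Otherwise there is nothing to prove.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:tower}]
We prove (1) by induction on $h$, the case $h=1$ having been given above. Let $\Phi(y)=0$ be a rigid system of five equations of order at most $h$ in $n_h$ unknowns. Since $n_h$ is even, there is a rigid system $\Psi(x)=0$ of $n_h$ equations of order at most one in $n_{h+1}$ unknowns. Then $\Phi(\Psi(x))=0$ is a rigid system of five equations of order at most $h+1$.

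For (2) we substitute derivatives for the unknowns, following Cohn \cite{Cohn1983} and Li \cite{Li2026}. Let $n=n_h$, let $\Phi_1,\ldots,\Phi_5$ be as in (1), and put $L=x_1+\cdots+x_n$. Define
$$u_i=\Phi_i(x_1',\ldots,x_n')+L\quad(1\leq i\leq5),\qquad u_i=L^{i-5}\quad(6\leq i\leq n).$$
The solutions are exactly the tuples of constants with sum zero. So the system is irreducible of dimension $n-1$. Every unknown occurs in every equation, so the weak and strong Jacobi numbers agree. Five rows of the order matrix have entries at most $h+1$ and the other rows are zero, so $J(u_1,\ldots,u_n)\leq5(h+1)$.
\end{proof}

For example, $h=4$ gives a system of dimension $255$ with Jacobi number at most $25$.

\begin{remark}
The coefficient $t$ is not essential. In any of our rigid systems, clear denominators, regard $t$ as one more unknown, and add the equation $t'=1$. Any value of this unknown is transcendental over $\QQ$ and generates a copy of $\QQ(t)$. So the new system has integer coefficients, is consistent, and has differential dimension zero over every differential field of characteristic zero. In particular the lower bound of Corollary~\ref{C:log}, and its upper bound increased by one, hold for every $K$.
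\end{remark}

\end{document}
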